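\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title[Frenkel's bound]{Lorentzian Kac-Moody algebras\\ and Frenkel's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Frenkel's conjectured bound on root multiplicities for all
symmetric Kac-Moody algebras of signature $(d-1,1)$, as soon as $d$ exceeds
an absolute constant. The proof combines the vertex representation with an
inequality between Jacobi's theta function and Euler's product.
\end{abstract}

\maketitle

\section{Introduction}

The vertex representation of affine Lie algebras \cite{FK} was extended by
I.~Frenkel \cite{F} to all symmetric generalized Cartan matrices, and Jing
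\cite{J} later gave its quantum version. Frenkel's purpose was to estimate
root multiplicities. Let $\sum_n p_c(n)q^n=\prod_{m\ge1}(1-q^m)^{-c}$. He
proposed that, for a root lattice of signature $(d-1,1)$, every root satisfies
\begin{equation}\label{frenkel}
\mult\al\le p_{d-2}\bigl(1-\tfrac12(\al|\al)\bigr),
\end{equation}
and he deduced this for $d=26$ from the no-ghost theorem \cite{GT}.

That argument works in no other dimension. In general the space of physical
states gives only Borcherds' weaker bound (\ref{borcherds}) below \cite{B},
and Kac, Moody and Wakimoto \cite{KMW} found that (\ref{frenkel}) fails for
$E_{10}$. For the rank three algebra $A_1^{++}$, Feingold and Frenkel
\cite{FF} computed the first two levels, Niemann \cite{N} obtained a nearby
bound, and Legros \cite{L} recently proved (\ref{frenkel}) with the help of a
computer. Computations of Kleinschmidt support (\ref{frenkel}) for $A_n^{++}$
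and $D_n^{++}$; see the survey \cite{CFL}.

In this paper we show that Frenkel's conjecture is true in all but finitely
many dimensions. \emph{There is an absolute constant $d_0$ such that
(\ref{frenkel}) holds for every root of every symmetric generalized Cartan
matrix of signature $(d-1,1)$ with $d\ge d_0$.} Nothing is assumed about the
shape of the diagram or the size of the entries, and the bound is attained in
each such dimension. We do not compute $d_0$, and we prove nothing new in
small rank.

We attach to each root a Levi subalgebra, and bound the root space by a tensor
product of modules whose weight multiplicities are controlled by the vertex
representation. Comparison with a free Lie algebra goes back to \cite{FF}, and
Legros \cite[Section 4]{L} combined it with a Gaussian estimate for the roots
of $A_1^{++}$ near the cusp. Theorem \ref{tensor} extends his estimate to
factors of unequal size. The main new ingredients are the choice of the Levi
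subalgebra (Lemma \ref{frame}) and an inequality (Lemma \ref{twobody}) which
gains a definite amount from each boson, at every scale. In large rank this
gain pays for ignoring the Serre relations, except at roots of bounded norm,
which need a different argument.

In section two we choose the Levi subalgebra. In section three we recall the
Fock space and state the theorem. Section four contains the analytic
estimates. Sections five and six treat roots of large and of bounded norm, and
the last section discusses equality.

\section{Kac-Moody algebras and their Levi subalgebras}

Our conventions are those of \cite{K}. Let $A=(a_{ij})_{i,j\in I}$ be a
symmetric generalized Cartan matrix of size $d$ and signature $(d-1,1)$. Let
$\g=\g(A)$, and let $Q=\bigoplus\Z\al_i$ be the root lattice, with
$(\al_i|\al_j)=a_{ij}$. We identify $J\subset I$ with its subdiagram, and write
$Q_J$ for its root lattice. If $X\subset I$ is affine, its basic null root is
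$\delta_X=\sum\delta_i\al_i$. For $\beta\in Q$ put $\mult\beta=\dim\g_\beta$ and
\[
N(\beta)=-\tfrac12(\beta|\beta),\qquad n(\beta)=N(\beta)+1,\qquad r=d-2.
\]

Real roots have multiplicity $1=p_r(0)$. An isotropic root is conjugate to a
multiple of some $\delta_X$ with $X\ne I$ \cite[Prop.~5.7]{K}, and has
multiplicity $|X|-1\le r=p_r(1)$. By Weyl invariance it remains to consider a
positive root $\al=\sum k_i\al_i$ with
\[
N=N(\al)\ge1,\qquad \nu_i=-(\al|\al_i)\ge0\quad(i\in I).
\]
We fix such a root and put $n=N+1$. Note that $2N=\sum k_i\nu_i$.

We need two elementary facts. The first is well known:
\begin{equation}\label{below}
2N(\beta)\le-(\al|\beta)\qquad\text{for }0\le\beta\le\al.
\end{equation}
Indeed, if $\beta=\sum k_iz_i\al_i$ with $0\le z_i\le1$, then
\[
2N(\beta)=\sum_i k_i\nu_iz_i^2+\sum_{i<j}a_{ij}k_ik_j(z_i-z_j)^2
\le\sum_i k_i\nu_iz_i.
\]
The second is that, for $t\in\mathbb R$ and $\Delta=\beta'-t\beta$,
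\begin{equation}\label{cone}
N(\beta')+\tfrac12(\Delta|\Delta)=-t(\beta|\beta')-t^2N(\beta).
\end{equation}

A \emph{frame} is a vector $\xi\in Q\otimes\mathbb R$ with $(\xi|\al_i)\le0$
for all $i$, such that either $(\xi|\xi)<0$ or $\xi=\delta_X$ for an affine
$X\subset I$. Then $(\xi|\al)<0$. We put
\begin{gather*}
J=\{i:(\xi|\al_i)=0\},\qquad S=I\setminus J,\\
k=\sum_{s\in S}k_s\ge1,\qquad t_s=\frac{(\xi|\al_s)}{(\xi|\al)}>0\quad(s\in S).
\end{gather*}
The form on $\xi^\perp$ is positive semidefinite, with radical $0$ or
$\mathbb R\delta_X$. So all components of $J$ are of finite type, except for $X$
when $\xi=\delta_X$. The image $\Lambda$ of $Q_J$ in the Euclidean space
$\xi^\perp/\mathrm{rad}$ is a sum of root lattices of types $A,D,E$. We call
the frame \emph{critical} if $|S|=1$ and $J$ is connected.

For $s\in S$ let $M_s=\bigoplus_{\beta\in\al_s+Q_J}\g_\beta$. For a sequence
$\mathbf s=(s_1,\dots,s_h)$ in $S$, let $Z_{\mathbf s}(\beta)$ be the
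multiplicity of $\beta$ in $M_{s_1}\otimes\dots\otimes M_{s_h}$:
\[
Z_{\mathbf s}(\beta)=\sum_{\substack{\beta_1+\dots+\beta_h=\beta\\
\beta_a\in\al_{s_a}+Q_J}}\ \prod_a\mult\beta_a .
\]
This does not depend on the order of $\mathbf s$. Let $Z$ denote
$Z_{\mathbf s}(\al)$ for a sequence containing each $s\in S$ exactly $k_s$
times. There are at most $d^k$ such sequences. The $M_s$ generate the sum of
the positive root spaces outside $Q_J$, so
\begin{equation}\label{words}
\mult\al\le d^kZ,\qquad\text{and}\qquad \mult\al\le Z/k\ \text{ if }|S|=1.
\end{equation}
The second inequality holds because a free Lie algebra has a basis of Lyndon
words, and a Lyndon word of length $k$ has $k$ distinct rotations.

\begin{lemma}\label{frame}
Let $0<\nu\le\sqrt N$. There is a frame in which every $s\in S$ satisfies
$\nu_s\ge\nu$ or $t_s\ge1/(30\nu)$.
\end{lemma}

\begin{proof}
Let $I_0=\{i:\nu_i<\nu\}$. If $I_0$ contains an affine diagram $X$ with
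$\sum\delta_i\le30$, take $\xi=\delta_X$. Then
$-(\xi|\al)=\sum\delta_i\nu_i\le30\nu$, so $t_s\ge1/(30\nu)$ for all $s\in S$.

Suppose there is no such $X$. We claim that all components of $I_0$ are finite
or affine. If $i,j\in I_0$ and $a_{ij}\le-3$, then $N(\al_i+\al_j)\ge1$, and
the reverse Cauchy-Schwarz inequality gives $\nu_i+\nu_j\ge2\sqrt N\ge2\nu$.
This is impossible. An indefinite component would contain a hyperbolic
subdiagram, which has at most ten vertices \cite[Ch.~4]{K}. As its entries are
at least $-2$, that subdiagram would contain an affine one with at most nine
vertices, and hence with $\sum\delta_i\le30$. This proves the claim.

If $I_0$ has an affine component $X$, take $\xi=\delta_X$. Then $S$ consists of
the neighbors of $X$, which lie outside $I_0$. Otherwise $I_0$ is of finite
type, and we let $\xi$ be the component of $\al$ orthogonal to $Q_{I_0}$. Then
$(\xi|\xi)<0$. The inverse of a finite Cartan matrix is nonnegative, so
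$\xi=\al+\sum_{i\in I_0}c_i\al_i$ with $c_i\ge0$. Hence
$(\xi|\al_s)\le-\nu_s<0$ for $s\notin I_0$, and $S=I\setminus I_0$.
\end{proof}

\section{Fock space representations}

Let $\mathcal F$ be the tensor product of the symmetric algebra on the symbols
$\al_i(-m)$, $m\ge1$, with the twisted group algebra of $Q$. This is the Fock
space of \cite{F}, the case $q=1$ of \cite{J}. The residues of the vertex
operators $Y(e^{\pm\al_i},z)$ define an action of $\g$ which commutes with the
Virasoro operators $L_m$. Let $P^j$ be the space of vectors of $L_0$-weight $j$
killed by all $L_m$ with $m>0$. By \cite{B}, $\mathfrak B=P^1/L_{-1}P^0$ is a
$Q$-graded Lie algebra which contains $\g$ if $A$ is indecomposable, and
\begin{equation}\label{borcherds}
\dim\mathfrak B_\beta=p_{d-1}(n(\beta))-p_{d-1}(n(\beta)-1)\qquad(\beta\ne0).
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. If $A$ is a
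symmetric generalized Cartan matrix of size $d\ge d_0$ and signature
$(d-1,1)$, then every root $\al$ of $\g(A)$ satisfies
\[
\mult\al\le p_{d-2}\bigl(1-\tfrac12(\al|\al)\bigr).
\]
\end{theorem}

The proof is completed in section six. We begin with the modules $M_s$, using
standard arguments of the kind found in \cite{GT,F}. Let
$\varphi(q)=\prod_{m\ge1}(1-q^m)$.

\begin{lemma}\label{levelone}
Let $J\subset I$, $s\notin J$ and $\beta\in\al_s+Q_J$. Then
$\mult\beta\le p_{|J|}(n(\beta))$. Moreover $\mult\beta\le p_{|J|-1}(n(\beta))$
in each of the following cases.
\begin{enumerate}
\item $J$ has an affine component $X$ with $(\al_s|\delta_X)\ne0$.
\item $J$ is of finite type, $|J|\ge2$, and either $n(\beta)\ne1$ or $\beta$ is
not orthogonal to $Q_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $M_s$ is an integrable lowest weight module for the Levi subalgebra
of $J$, so it is irreducible \cite[Cor.~10.4]{K}. The vector
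$e^{\al_s}\in P^1$ generates a module with the same lowest weight, which
therefore maps onto $M_s$. Its vectors of weight $\beta$ lie in $P^1$ and have
the form $f\otimes e^\beta$, where $f$ is a polynomial of degree $n(\beta)$ in
the $\al_i(-m)$, $i\in J$. This gives the first bound.

In case (1), choose a basis of $\mathbb CQ_J$ containing $\delta=\delta_X$, and
grade polynomials by the number of factors $\delta(-m)$. Since
$\delta\perp Q_J$, for $m>0$ the operator $L_m$ is the sum of
$m(\beta|\delta)\,\partial/\partial\delta(-m)$ and an operator preserving this
grading. So the lowest nonzero component of $f$ contains no $\delta(-m)$. Thus
$f$ is determined by its $\delta$-free part.

In case (2), the operators $L_m$ with $m>0$ act as in the unitary Fock module of
$|J|$ bosons whose momentum $\lambda$ is the projection of $\beta$. The central
charge exceeds $1$, so the irreducible Virasoro summands of positive weight are
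Verma modules \cite{KR}. A summand of weight zero occurs only when $\lambda=0$,
and has character $(1-q)/\varphi(q)$. Hence the primary vectors are counted by
$\varphi^{1-|J|}$ if $\lambda\ne0$, and by $\varphi^{1-|J|}+q$ if $\lambda=0$.
\end{proof}

\begin{lemma}\label{majorant}
Fix a frame. Put $\rho=r$ if it is critical and $\rho=r-1$ otherwise. Let
$s\in S$ and $\beta\in\al_s+Q_J$.
\begin{enumerate}
\item $\mult\beta$ is at most the coefficient of $q^{n(\beta)}$ in
$\varphi(q)^{-\rho}(1-q)^{-2}$.
\item If the frame is critical, then $\mult\beta\le p_r(n(\beta))$.
\item If $k=1$, then $\mult\al\le p_r(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J'$ be a nonempty union of components of $J$. By Lemma \ref{levelone}, the
multiplicities on $\al_s+Q_{J'}$ are bounded by the coefficients of
$\varphi^{1-|J'|}(1-q)^{-1}$. (If $|J'|=1$ they are at most $1$.) This proves
(1) when $|S|\ge2$ or $J$ is connected; the case $J=\emptyset$ is trivial. In the
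remaining case split $J$ into two such unions $J_1,J_2$, with
$|J_1|+|J_2|=d-1$. For $\gamma_i\in Q_{J_i}$ we have
\begin{align*}
\mult(\al_s+\gamma_1+\gamma_2)&\le\mult(\al_s+\gamma_1)\mult(\al_s+\gamma_2),\\
n(\al_s+\gamma_1+\gamma_2)&=n(\al_s+\gamma_1)+n(\al_s+\gamma_2),
\end{align*}
and (1) follows. For (2), the exception in Lemma \ref{levelone} cannot occur,
since a null vector $\beta\in\al_s+Q_J$ orthogonal to $Q_J$ would be orthogonal
to $Q$. For (3), use the first bound of Lemma \ref{levelone} if $|J|\le r$, and
the second if $|J|=r+1$.
\end{proof}

\section{Theta functions and tensor products}

From now on $C$ and $c$ are positive absolute constants which may change from
line to line, and $\asymp$ means equality up to such constants. For $x>0$ put
\[
\ell(x)=-\log\varphi(e^{-x}),\quad \theta(x)=\sum_{m\in\Z}e^{-xm^2/2},\quad
\omega(x)=\max(1,1/x).
\]
We have $\ell(x)=\sum_{m\ge1}a_me^{-mx}$ with $a_m=\sum_{j|m}1/j\ge1$, and
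\begin{equation}\label{sizes}
|\ell^{(j)}(x)|\asymp e^{-x}\omega(x)^{j+1}\qquad(0\le j\le3).
\end{equation}
With $x^*=4\pi^2/x$, the classical transformation laws read
\begin{equation}\label{modular}
\ell(x)=\frac{\pi^2}{6x}+\frac12\log\frac x{2\pi}-\frac x{24}+\ell(x^*),\qquad
\theta(x)=\sqrt{2\pi/x}\;\theta(x^*).
\end{equation}

\begin{lemma}\label{local}
Let $b\ge1$ be an integer, $E=-b\ell'(x)$ and $V=b\ell''(x)$. As
$be^{-x}\to\infty$ we have, uniformly in $b$, $x$ and $m\in\Z$,
\[
\sqrt{2\pi V}\,p_b(m)\,e^{-xm-b\ell(x)}=e^{-(m-E)^2/2V}+o(1).
\]
\end{lemma}

\begin{proof}
The numbers $p_b(m)e^{-xm-b\ell(x)}$ form a probability distribution with
characteristic function $\chi(z)=\exp(b\sum a_me^{-mx}(e^{imz}-1))$. Write
$\omega=\omega(x)$ and $R=V/\omega^2\asymp be^{-x}\omega$. By (\ref{sizes}),
\[
\log\chi(z)=iEz-Vz^2/2+O(|z\sqrt V|^3/\sqrt R).
\]
For $q=e^{-x}$ and $|z|\le\pi$ we have
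\begin{align*}
\sum_m q^m(1-\cos mz)&=\frac{q(1+q)(1-\cos z)}{(1-q)((1-q)^2+2q(1-\cos z))}\\
&\ge cq\omega\min(\omega^2z^2,1).
\end{align*}
So $|\chi(z)|\le\exp(-c\min(Vz^2,R))$. Since $R\to\infty$ and
$\sqrt V\le CR^{3/2}$, Fourier inversion gives the result.
\end{proof}

For a Euclidean lattice $\Lambda$ put
$\Theta_\Lambda(v)=\sum_{\lambda\in\Lambda}e^{-v|\lambda|^2/2}$. By Poisson
summation, the same sum over any translate of $\Lambda$ is at most
$\Theta_\Lambda(v)$. The next lemma is an easy case of a question about
integral lattices discussed in \cite{RS}.

\begin{lemma}\label{rootlattice}
If $\Lambda$ is a sum of root lattices of types $A,D,E$, of total rank $m$, then
$\Theta_\Lambda(v)\le\theta(v)^m$. If $\Lambda$ is $A_m$ or $D_m$, then
$\Theta_\Lambda(v)\le\theta(v)^{m-1}\theta(2v)$.
\end{lemma}

\begin{proof}
If a basis has squared Gram-Schmidt lengths $g_i$, summing over one coordinate
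at a time gives $\Theta_\Lambda(v)\le\prod\theta(g_iv)$. The simple roots of
$A_m$ give $g_i=(i+1)/i$. The basis
$2\varepsilon_1,\varepsilon_1+\varepsilon_2,\dots,\varepsilon_1+\varepsilon_m$
of $D_m$ gives $4,1,\dots,1$.

The lattice $E_m$ consists of the vectors $(x_1,\dots,x_{m-1},\sqrt{9-m}\,z)$
with the $x_i$ and $z$ all in $\Z$ or all in $\Z+\frac12$, and with
$\sum x_i+(9-m)z$ even. Detect the parity by a sign. The signed half-integral
sum vanishes, and each sum over $z$ is at most $\theta$ in absolute value. In
terms of Jacobi's series $\theta_2$, $\theta_3=\theta$, $\theta_4$ we get
\[
\Theta_{E_m}\le\tfrac12(\theta_2^{m-1}+\theta_3^{m-1}+\theta_4^{m-1})\theta
\le\theta^m,
\]
because $\theta_2^4+\theta_4^4=\theta_3^4$.
\end{proof}

The following inequality supplies the gain. Let $\kappa(x)=(x/2)/\sinh(x/2)$.
This function is decreasing, and $\kappa(x)\ge xe^{-x/2}$.

\begin{lemma}\label{twobody}
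For $u\ge u'>0$ put $v=u+u'$, $w=uu'/v$ and
\[
D(u,u')=\ell(w)-\ell(u)-\ell(u')-\log\theta(v).
\]
Then $D(u,u')\ge v/800$ if $v\le10$, and $D(u,u')\ge\kappa(u')^2/(4v)$ if
$v\ge10$.
\end{lemma}

\begin{proof}
Note that $w\le v/4$. By (\ref{modular}),
\[
D(u,u')=\frac{v-w}{24}+\ell(w^*)-\ell(u^*)-\ell(u'^*)-\log\theta(v^*).
\]
The functions $z\ell(z)$ and $z(\theta(z)-1)$ decrease term by term for
$z\ge2$. At $z=4\pi^2/10$ we have $\ell(z)<0.02$ and $\theta(z)-1<0.28$. Hence
$\ell(x^*)\le0.002x$ and $\log\theta(x^*)\le0.028x$ for $x\le10$. For $v\le10$
this gives $D(u,u')\ge v/32-0.03v=v/800$.

Let $v\ge10$. Since $\ell(x)=\sum_jj^{-1}(e^{jx}-1)^{-1}$ and $u'-w=u'^2/v$,
\begin{align*}
\ell(w)-\ell(u')&\ge\frac1{e^w-1}-\frac1{e^{u'}-1}
\ge\frac{u'-w}{4\sinh(w/2)\sinh(u'/2)}\\
&=\frac{\kappa(w)\kappa(u')}u\ge\frac{\kappa(w)\kappa(u')}v.
\end{align*}
The last quantity is at least
$\kappa(v/4)\kappa(v/2)/v\ge(v/8)e^{-3v/8}\ge4.3e^{-v/2}$. As $u\ge v/2\ge5$, we
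have $\ell(u)+\log\theta(v)\le3.03e^{-v/2}$, which is less than three quarters
of it. Finally $\kappa(w)\ge\kappa(u')$.
\end{proof}

Fix a frame and a sequence $\mathbf s=(s_1,\dots,s_h)$ in $S$, ordered so that
the numbers $\tau_a=t_{s_a}/\sum_bt_{s_b}$ are nonincreasing. For $x>0$ put
\[
T_a=\tau_1+\dots+\tau_a,\qquad u_a=x/\tau_a,\qquad
v_a=u_a+x/T_{a-1}\quad(a\ge2).
\]
Let $F(u)=e^{\rho\ell(u)}(1-e^{-u})^{-2}$, with $\rho$ as in Lemma
\ref{majorant}.

\begin{theorem}\label{tensor}
For every $\beta$ we have $Z_{\mathbf s}(\beta)\le e^{xN(\beta)}G(x)$, where
\[
G(x)=\prod_{a=1}^he^{u_a}F(u_a)\prod_{a=2}^h\theta(v_a)^{d-1}.
\]
\end{theorem}

\begin{proof}
Let $\beta=\sum\beta_a$ with $\beta_a\in\al_{s_a}+Q_J$. The vector
$\beta_a-\tau_a\beta$ lies in $\xi^\perp$; let $\Delta_a$ be its image in
$\xi^\perp/\mathrm{rad}$. Each $\Delta_a$ ranges over a translate of $\Lambda$,
and $\sum\Delta_a=0$. Multiplying (\ref{cone}) by $u_a$ and summing gives
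\begin{equation}\label{energy}
\sum_a u_an(\beta_a)=xN(\beta)+\sum_a u_a-\frac12\sum_a u_a|\Delta_a|^2 .
\end{equation}
The pair $(\Delta_a,n(\beta_a))$ determines $\beta_a$, since adding $\delta_X$
changes $n(\beta_a)$ when $\xi=\delta_X$. So Lemma \ref{majorant}(1) gives
\[
Z_{\mathbf s}(\beta)\le e^{xN(\beta)}\prod_a e^{u_a}F(u_a)
\sum_{\Delta}e^{-\sum_a u_a|\Delta_a|^2/2}.
\]
Put $\Sigma_a=\Delta_1+\dots+\Delta_a=-\sum_{b>a}\Delta_b$. Completing squares
successively,
\[
\sum_{a=1}^h u_a|\Delta_a|^2=\sum_{a=2}^h
v_a\bigl|\Delta_a-(\tau_a/T_a)\Sigma_a\bigr|^2 .
\]
Summing over $\Delta_2,\Delta_3,\dots,\Delta_h$ in this order, we obtain
\begin{equation}\label{gauss}
\sum_{\Delta}e^{-\sum_a u_a|\Delta_a|^2/2}\le\prod_{a=2}^h\Theta_\Lambda(v_a).
\end{equation}
Now apply Lemma \ref{rootlattice}; the rank of $\Lambda$ is at most $d-1$.
\end{proof}

\section{Roots of large norm}

\begin{theorem}\label{large}
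There is an absolute constant $N_0$ such that $\mult\al\le p_r(n)$ whenever
$N\ge N_0$ and $d\ge N_0$.
\end{theorem}

This section is devoted to the proof. All limits are taken as
$\min(N,d)\to\infty$. Define $y>0$ by $-r\ell'(y)=n$. By (\ref{sizes}),
$n\asymp de^{-y}\omega(y)^2$. In particular $re^{-y}\to\infty$, and Lemma
\ref{local} gives
\begin{equation}\label{lower}
p_r(n)=\frac{(1+o(1))\,e^{yn+r\ell(y)}}{\sqrt{2\pi r\ell''(y)}}
\ge\frac{c\,e^{yn+r\ell(y)}}{\sqrt{d\,\omega(y)^3}}.
\end{equation}
We also have
\begin{equation}\label{scale}
y^2N/\log^2d\to\infty .
\end{equation}
Indeed, if $n\le\sqrt d$ then $y\ge\log(r/n)\ge\frac13\log d$, and if
$n\ge\sqrt d$ then $y^2N\ge c\sqrt d$.

Put $U=3000\log d$. By (\ref{scale}) we may choose a frame by Lemma \ref{frame}
with $\nu=100y^{-1}\log d$. By Lemma \ref{majorant}(3) we may assume $k\ge2$.
Call $s\in S$ \emph{heavy} if $y/t_s\le U$, and \emph{light} otherwise. A light
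vertex satisfies $y\nu_s\ge100\log d$.

\begin{lemma}\label{light}
If $s$ is light, then
$\sum_{\beta\in\al_s+Q_J}\mult\beta\;e^{y(\al|\beta)/3}\le d^{-15}$.
\end{lemma}

\begin{proof}
For a root $\beta$ in the sum put $b=-y(\al|\beta)$, $\Delta=\beta-t_s\al$ and
$E=n(\beta)+|\Delta|^2/2\ge0$. Then $b\ge y\nu_s\ge100\log d$, and
$b\ge(y/t_s)(E-1)$ by (\ref{cone}). Let $u=4\log d$. The first inequality for
$E\le2$, and the second for $E\ge2$, show that $b/6\ge uE$. Hence
$e^{-b/3}\le d^{-16}e^{-uE}$. As in Theorem \ref{tensor}, the sum is at most
$d^{-16}F(u)\theta(u)^{d-1}=d^{-16}(1+o(1))$.
\end{proof}

Among the $k$ factors of the tensor product defining $Z$, suppose that $h$ are
heavy. We apply the notation of Theorem \ref{tensor} to the sequence of heavy
factors, with $G=1$ if $h=0$. Note that $\tau_a\ge t_{s_a}\ge y/U$.

Fix the weights $\beta'$ of the light factors. The heavy factors then have total
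weight $\beta=\al-\sum\beta'$, and contribute nothing unless $0\le\beta\le\al$.
In that case $N(\beta)\le N+\frac12\sum(\al|\beta')$ by (\ref{below}). So
(\ref{words}), Theorem \ref{tensor} and Lemma \ref{light} give
\begin{equation}\label{master}
\mult\al\le d^{\,h-14(k-h)}e^{xN}G(x)\qquad\text{for }2y/3\le x\le y.
\end{equation}

Suppose first that $h\le1$, so that $k-h\ge1$. If $h=1$ the frame is not
critical, since $|S|\ge2$. Hence for both $h=0$ and $h=1$ we have
$G(y)\le C\omega(y)^2e^{y+(r-1)\ell(y)}$. By (\ref{lower}),
\[
\mult\al/p_r(n)\le Cd^{-12}\omega(y)^{7/2}e^{-\ell(y)}\le Cd^{-12}<1.
\]

From now on let $h\ge2$, and put
\[
\Phi=\sum_{a=1}^h\ell(u_a)+\sum_{a=2}^h\log\theta(v_a).
\]
We have $u_a\le U$ and $d-1-\rho\le2$. Both $(1-e^{-u_a})^{-1}$ and
$\theta(v_a)^2$ are at most $C(1+1/u_a)$. Also $\omega(y)\le\prod(1+1/u_a)$,
because $\sum1/u_a=1/x$. Therefore (\ref{lower}) and (\ref{master}) give
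\begin{equation}\label{ratio}
\begin{split}
\log\frac{\mult\al}{p_r(n)}\le{}&\sum_{a=1}^h
\Bigl(C\log d+5\log\Bigl(1+\frac1{u_a}\Bigr)\Bigr)\\
&-(y-x)N+\rho\Phi-r\ell(y).
\end{split}
\end{equation}
We distinguish two ranges of $y$, separated by an absolute constant $y_0\ge1$
to be chosen below.

\subsection*{The range $y\ge y_0$}
Take $x=y\max(\tau_1,2/3)$. Then $u_1\ge y$ and $y-x\ge y(1-\tau_1)/3$. For
$a\ge2$ we have $\tau_a\le1/2$ and $v_a\ge4x/T_a\ge4x$. So both $u_a$ and
$v_a/2$ are at least
\[
\max\Bigl(\frac{4y}3,\frac y{3\tau_a}\Bigr)\ge y+\frac y{12\tau_a}.
\]
Hence $\ell(u_a)+\log\theta(v_a)\le C\tau_ae^{-y}$, and
\[
\rho\Phi-r\ell(y)\le Cre^{-y}(1-\tau_1)\le CN(1-\tau_1).
\]
Choose $y_0\ge6C$ for this last constant. Then the second line of (\ref{ratio})
is at most $-yN(1-\tau_1)/6$. Since $1-\tau_1\ge(h-1)y/U\ge hy/(2U)$, the right
side of (\ref{ratio}) is at most $h(C\log d-y^2N/(12U))$. This is negative by
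(\ref{scale}).

\subsection*{The range $y\le y_0$}
Take $x=y$ and put $D_a=D(u_a,y/T_{a-1})$ for $a\ge2$. The number $w$ of Lemma
\ref{twobody} is then $y/T_a$, so the sum telescopes:
\begin{equation}\label{telescope}
\Phi=\ell(y)-\sum_{a=2}^hD_a,\qquad D_a>0 .
\end{equation}
The second line of (\ref{ratio}) becomes $-\rho\sum D_a-(r-\rho)\ell(y)$.

Let $h'$ be the number of indices with $u_a\ge d^{-1/2}$. These form a final
segment, so at least $h'/2$ of them satisfy $a>h/2$. For such an index we have
$T_{a-1}\ge T_a/2\ge1/4$, whence $y/T_{a-1}\le4y_0$, and
$d^{-1/2}\le v_a\le2U$. Lemma \ref{twobody} gives $D_a\ge cd^{-1/2}$. Thus
$\rho\sum D_a\ge c\sqrt d\,h'$, which exceeds the contribution $Ch'\log d$ of
these $h'$ indices to the first line of (\ref{ratio}).

If the frame is not critical, then $(r-\rho)\ell(y)\ge c/y=\sum_ac/u_a$. For
$u_a<d^{-1/2}$ the term $c/u_a$ exceeds the $a$-th term of the first line. So
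the right side of (\ref{ratio}) is negative.

If the frame is critical, then $h=k$ and every $u_a$ equals $u=ky$. We are done
unless $u<d^{-1/2}$.

\subsection*{A critical frame with $u<d^{-1/2}$}
Here $J$ is finite or affine of type $A$ or $D$, and $u\le v_a\le2u\to0$. By
Lemma \ref{twobody} we have $D_a\ge u/800$, so (\ref{telescope}) gives
\begin{equation}\label{gain}
ku+r\Phi\le r\ell(y)\qquad\text{for }r\ge1600.
\end{equation}
We repeat the proof of Theorem \ref{tensor} with $x=y$, now using Lemma
\ref{majorant}(2). Recall that $\ell''(z)\sim\pi^2/(3z^3)$ as $z\to0$.

Let $J$ be affine, so that $\Lambda$ is $A_r$ or $D_r$. For fixed
$(\Delta_a)$, equation (\ref{energy}) determines $m=\sum n(\beta_a)$. The
corresponding terms of $Z$ add up to at most
\[
p_{rk}(m)\le\frac{(1+o(1))\,e^{um+rk\ell(u)}}{\sqrt{2\pi rk\ell''(u)}},
\]
by Lemma \ref{local}. Since $\theta(2v)/\theta(v)\to2^{-1/2}$ as $v\to0$, Lemma
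\ref{rootlattice} gives $\Theta_\Lambda(v_a)\le\frac34\theta(v_a)^r$. Combining
(\ref{energy}), (\ref{gauss}), (\ref{lower}) and (\ref{gain}), we find
\[
\frac Z{p_r(n)}\le(1+o(1))\Bigl(\frac34\Bigr)^{k-1}
\sqrt{\frac{\ell''(y)}{k\ell''(u)}}=(1+o(1))\,k\Bigl(\frac34\Bigr)^{k-1}.
\]
As $\mult\al\le Z/k$ and $k\ge2$, we conclude that $\mult\al<p_r(n)$.

Let $J$ be finite, so that $\Lambda$ has rank $r+1$ and $\Delta_a$ determines
$\beta_a$. For each factor we use $p_r(m)\le C(u^3/r)^{1/2}e^{um+r\ell(u)}$,
from Lemma \ref{local}. We also have
$\Theta_\Lambda(v_a)\le Cu^{-1/2}\theta(v_a)^r$. The same four relations give
\[
\frac Z{p_r(n)}\le C^k\Bigl(\frac r{y^3}\Bigr)^{1/2}
\Bigl(\frac{u^3}r\Bigr)^{k/2}u^{-(k-1)/2}
=C^kk^{3/2}\Bigl(\frac u{\sqrt r}\Bigr)^{k-1}<1 .
\]
This proves Theorem \ref{large}.\qed

\section{Roots of bounded norm}

Theorem \ref{main} follows from Theorem \ref{large} and the next result, applied
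to each $N<N_0$.

\begin{theorem}\label{bounded}
For each $N\ge1$ there is $d(N)$ such that $\mult\al\le p_r(n)$ whenever
$d\ge d(N)$.
\end{theorem}

In this section constants may depend on $N$. Suppose that $d$ is large and
\begin{equation}\label{contra}
\mult\al>p_r(n).
\end{equation}
The support of $\al$ is connected and Lorentzian. If it had $d'<d$ vertices,
(\ref{borcherds}) applied to it would give $\mult\al\le p_{d'-1}(n)\le p_r(n)$.
So $A$ is indecomposable and all $k_i\ge1$.

Let $I_1=\{s:\nu_s>0\}$. From $\sum k_s\nu_s=2N$ we get $|I_1|\le2N$ and
\[
\sum_{s\in I_1}\sum_{i\ne s}|a_{is}|k_i=\sum_{s\in I_1}(\nu_s+2k_s)\le6N.
\]
Hence $I\setminus I_1$ has at most $6N$ components. They are of finite type,
being orthogonal to $\al$. So there is a chain of simple roots
$\varepsilon_a-\varepsilon_{a+1}$, $1\le a<m$, of type $A_{m-1}$ and orthogonal
to $\al$, with $m\ge cd$. For any such chain put
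\[
\gamma_j=\varepsilon_1+\dots+\varepsilon_j-\varepsilon_{m-j+1}-\dots-\varepsilon_m ,
\]
so that $n(\al+\gamma_j)=n-j$.

\begin{lemma}\label{chain}
Under (\ref{contra}), $\al+\gamma_n$ is a root, and $\al+\gamma_{n-1}$ is an
isotropic root of multiplicity $d-2$.
\end{lemma}

\begin{proof}
Let $W=\bigoplus_\gamma(\mathfrak B/\g)_{\al+\gamma}$, where $\gamma$ runs over
the root lattice of the chain. This is a finite-dimensional
$\mathfrak{sl}_m$-module whose weights satisfy $|\gamma|^2\le2n$. Let $b_j$ be
the multiplicity of $\gamma_j$ in $W$. By (\ref{borcherds}) and (\ref{contra}),
$b_0$ is less than the coefficient of $q^n$ in
$\varphi^{-r}((1-q)\varphi^{-1}-1)$. Since $(1-q)\varphi^{-1}-1=q^2+\cdots$, we
get $b_0\le Cd^{n-2}$.

For $1\le j\le n$ consider the subalgebra $\mathfrak{sl}_{m'}$ on the
coordinates $j,\dots,m-j+1$. The eigenvalues of its Casimir operator on $W$ are
at most $Cm$, since the weights have bounded norm. The space
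$W_{\gamma_{j-1}}$ has weight zero for this subalgebra, so the Casimir operator
acts on it as $\sum_\beta e_{-\beta}e_\beta$, summed over all $m'(m'-1)$ roots.
Each $\gamma_{j-1}+\beta$ is conjugate to $\gamma_j$. By
$\mathfrak{sl}_2$-theory each $e_{-\beta}e_\beta$ therefore has trace at least
$2b_j$. Taking traces gives $b_{j-1}\ge cm\,b_j$.

It follows that $b_{n-1}\le C/d$, so $b_{n-1}=b_n=0$. Now apply
(\ref{borcherds}).
\end{proof}

The root $\delta'=\al+\gamma_{n-1}$ is conjugate to a multiple of some
$\delta_X$, and its multiplicity shows that $I=X\cup\{j\}$ for a single vertex
$j$. Since $(\delta'|\varepsilon_1-\varepsilon_n)=1$, we have
$(\delta_X|\al_j)=-1$. Thus $j$ is joined by one simple edge to a vertex with
$\delta_i=1$. In other words, the diagram is $A_r^{++}$ or $D_r^{++}$.

We now use the frame $\delta_X$, so that $k=k_j$. By Lemma \ref{majorant}(3),
$k\ge2$. Realize $\Lambda$ as $A_r\subset\Z^{r+1}$ or $D_r\subset\Z^r$. Write
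the elements of $Q$ as triples $(k,l;\mu)$ with $\mu\in\Lambda$, where
\[
N(k,l;\mu)=kl-\tfrac12|\mu|^2,\qquad \al_j=(1,-1;0),\qquad\delta_X=(0,1;0).
\]
For $\al=(k,l;\mu)$, the conditions $\nu_i\ge0$ say that $l\ge k$, that $-\mu$
is dominant, and that $|(\mu|\beta)|\le k$ for all roots $\beta$ of $\Lambda$.

Since $k=\sum\delta_i\nu_i\le4N$ and $l=k+\nu_j\le6N$, the norm of $\mu$ is
bounded. So all but boundedly many coordinates of $\mu$ vanish, and we may apply
Lemma \ref{chain} to the chain formed on these coordinates. The root
$\al+\gamma_n$ is a sum of $k$ roots $(1,l_a;\lambda_a)$, each with
$|\lambda_a|^2\le2l_a+2$. Writing $\|\cdot\|_1$ for the sum of the absolute
values of the coordinates, we get
\begin{equation}\label{lone}
\|\mu\|_1+2n\le\sum_a\|\lambda_a\|_1\le\sum_a|\lambda_a|^2\le2(l+k).
\end{equation}

Put $\sigma=k/2$ in type $A$, and $\sigma=\max(k/2,\max_a|\mu_a|)$ in type $D$.
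Then $k/2\le\sigma\le k$ and
\[
|\mu|^2\le\sigma^2+(k-\sigma)(\|\mu\|_1-\sigma).
\]
In type $A$ this holds because $\sum\mu_a=0$ and $\max\mu_a-\min\mu_a\le k$. In
type $D$ it holds because $|\mu_a|+|\mu_b|\le k$ for $a\ne b$. Together with
(\ref{lone}) and $l\ge k$, it gives
\[
2N=2kl-|\mu|^2\ge(2\sigma-k)(2k-\sigma)+2(k-\sigma)(N+1).
\]
If $\sigma<k$, then $k-\sigma\ge1$, a contradiction. So the type is $D$ and
$\mu=-k\varepsilon_1$. Now (\ref{lone}) reads $2l(k-1)\le(k-1)(k+2)$, which
forces $k=l=2$. Hence
\begin{equation}\label{special}
\al=(2,2;-2\varepsilon_1),\qquad N=2.
\end{equation}

We compute the multiplicity of this root directly. It is orthogonal to every
simple root except $\al_1=\varepsilon_1-\varepsilon_2$, whose coefficient in
$\al$ is $2$. Deleting that vertex leaves $D_{r+1}$, and the part of $\g$ of
degree one in $\al_1$ is $\bigwedge^3V$ with $V=\mathbb C^{2r+2}$. The part of
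degree two is $\bigwedge^2(\bigwedge^3V)$ modulo the irreducible module
$[2,2,1,1]$ generated by the Serre relation. For $GL(V)$ we have
$\bigwedge^2(\bigwedge^3V)=\bigwedge^6V\oplus S_{(2,2,1,1)}V$. By Littlewood's
restriction rule, the last summand restricts to
$[2,2,1,1]\oplus[2,1,1]\oplus[1,1]$, and
$[2,1,1]\oplus[1,1]=\bigwedge^2(\bigwedge^2V)$. Thus $\g_\al$ is the zero weight
space of $\bigwedge^6V\oplus\bigwedge^2(\bigwedge^2V)$, and
\begin{equation}\label{equal}
\mult\al=\binom{r+1}3+3\binom{r+1}2=\frac{r(r+1)(r+8)}6=p_r(3).
\end{equation}
This contradicts (\ref{contra}). Theorems \ref{bounded} and \ref{main} are
proved.\qed

\section{Equality and further remarks}

The bound of Theorem \ref{main} cannot be lowered for any $d$ or any norm. The
level one part of $A_r^{++}$ or $D_r^{++}$ is the basic representation, so each
level one root has multiplicity exactly $p_r(n(\al))$ by \cite{FK}, and every
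value of $n(\al)\ge0$ occurs. Formula (\ref{equal}) shows that the level two
root (\ref{special}) of $D_r^{++}$ attains the bound as well.

If a diagram of indefinite type becomes of finite type after one vertex is
deleted, its signature is $(d-1,1)$. So in large rank the theorem covers $E_n$
and all other indefinite star-shaped diagrams, besides the over-extended and
very-extended series of types $A$ and $D$ and the complete graphs.

The Lorentzian signature is essential to our proof, since it makes $\xi^\perp$
positive semidefinite. We have also used that the simple roots are linearly
independent, which Frenkel's theorem for $d=26$ does not require. That theorem,
and the term $x/24$ in (\ref{modular}) which produces the gain in Lemma
\ref{twobody}, suggest that one may take $d_0=26$. Our estimates are far from
proving this.

\end{document}
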